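\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\bV{\mathbf{V}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\rH{\mathrm{H}}
\newcommand\rT{\mathrm{T}}
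\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\an{\mathrm{an}}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}

\title{On the Hitchin fibration for character varieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the character variety of a smooth complex projective variety of any dimension, with coefficients of characteristic $p$. We prove that harmonic maps to buildings send the Berkovich space of each irreducible component onto a complex algebraic variety of spectral data of half its dimension. In particular every component has even dimension.
\end{abstract}

\section{Introduction}

A basic feature of the integrable system of Hitchin \cite{Hitchin} is an equality of three numbers: half the dimension of the moduli space of Higgs bundles on a curve, the dimension of the base, and the genus of the spectral curve. For a smooth complex projective variety $X$ of arbitrary dimension, Simpson \cite{Simpson} shows that the complex character variety of $\pi_1(X)$ is homeomorphic to a moduli space of Higgs bundles, on which the Hitchin map is proper. Its components have even dimension, because of the hyperk\"ahler structure \cite{Fujiki}. Chen and Ng\^o \cite{CN1,CN2} factor the Hitchin map through the space of spectral data
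\[
\cA_X\subset\bigoplus_{i=1}^n \rH^0(X,\mathrm{S}^i\Omega^1_X).
\]
A point $a\in\cA_X$ is a family of $0$-cycles of length $n$ in the fibers of $\rT^*_X$, and these sweep out a spectral cover $Y_a\to X$. In higher dimension $Y_a$ can be singular even for general $a$, and the image of the Hitchin map is hard to determine, see \cite{HLZ}.

In this paper we keep $X$ over $\CC$ and take coefficients in $k=\overline{\FF}_p$. Let $\cM$ be the character variety of semisimple representations $\pi_1(X)\to\GL_n(k)$. Nothing forces a component of $\cM$ to lift to characteristic zero. There are no harmonic metrics, and the hard Lefschetz theorem, which supplies the symplectic form over $\CC$, fails modulo $p$.

What remains is the theorem of Gromov and Schoen \cite{GS}. A semisimple local system over $\FF_q((t))$ carries a pluriharmonic family of norms, and the derivative of this family is a \emph{complex} spectral datum $a\in\cA_X$, see \cite{Eyssidieux,DM}. This is how Brunebarbe, Klingler and Totaro \cite{BKT} obtain a nonzero symmetric differential when $\dim\cM>0$. It is natural to let the local system vary in the Berkovich space $\cM^\an$ of multiplicative seminorms on $k[\cM]$. The spectral data so obtained form a real cone in $\cA_X$, with no evident complex structure. We prove that this cone is a complex variety and that Hitchin's equalities hold for it.

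\begin{theorem}\label{main}
Let $X$ be a smooth connected complex projective variety, let $p$ be any prime and let $n\geq1$. The spectral data of pluriharmonic norms define a continuous proper map
\[
h:\cM^\an\to\cA_X .
\]
For every irreducible component $M$ of $\cM$, the image $h(M^\an)$ is a closed complex algebraic subvariety of $\cA_X$, stable under $\CC^*$. If $A$ is an irreducible component of this image and $a$ is a general point of $A$, then
\begin{equation}\label{main-formula}
\dim_k M=2\dim_\CC A=\dim_\QQ \mathrm{Gr}^W_1\rH^1(Y_a,\QQ).
\end{equation}
\end{theorem}

\begin{corollary}\label{even}
Over an algebraically closed field of positive characteristic, every irreducible component of the $\GL_n$-character variety of $\pi_1(X)$ has even dimension, at most $2\dim\cA_X$.
\end{corollary}

Thus a semisimple representation over $\FF_q(t)$ with nonconstant character always has deformations other than those obtained by moving $t$. Like the weak integrality property of de Jong and Esnault \cite{dJE}, the corollary restricts the groups that can occur as $\pi_1(X)$, see example \ref{example}.

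In sections 2 and 3 we construct $h$, and show that the real periods of the spectral cover are locally logarithms of absolute values of functions on $\cM$. This is the picture of a non-archimedean torus fibration proposed by Kontsevich and Soibelman \cite{KoSo}. The main difficulty is to produce enough local systems to fill the torus. In sections 4 and 5 we do so by twisting a given local system by characters of $\rH_1(Y_a,\ZZ)$. Theorem \ref{main} is proved in section 6.

On curves, twisting of this kind is the non-abelianization of Gaiotto, Moore and Neitzke \cite{GMN}, see also \cite{Kuwagaki,CasalsNho}. Its relation to buildings was studied by Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. In higher dimension there are obstructions, and $Y_a$ has arbitrary singularities and multiplicities. We are guided by the principle that a holomorphic Lagrangian bounds no holomorphic discs for a generic phase \cite{SV}. To apply it we do not use Floer theory. We use the microsupport of sheaves with an extra real variable, an idea of Tamarkin \cite{Tamarkin}.

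We regard $\cA_X$, $Y_a$ and $\cM$ as reduced varieties. For $k[\cM]$ we take the algebra generated by the coefficients of the characteristic polynomials of elements of $\pi_1(X)$; the invariant-theoretic quotient is finite and bijective over its spectrum. A valued field is a field complete for a non-archimedean absolute value. We write $s\equiv t$ when $|s-t|<|s|$. Valued fields will be enlarged freely, and we use that two extensions of a valued field embed in a third.

\section{Pluriharmonic norms}

Let $a\in\cA_X$, let $\pi:Y_a\to X$ be the projection and let $\lambda$ be the tautological one-form of $\rT^*_X$. Let $X_a^\circ\subset X$ be the open set where the fibers of $\pi$ have maximal cardinality, and put $Y_a^\circ=\pi^{-1}(X_a^\circ)$. Locally on $X_a^\circ$, the datum $a$ is a collection of holomorphic forms $\lambda_1,\dots,\lambda_n$, which we call its sheets. Two sheets are identical or nowhere equal. The datum $ca$, for $c\in\CC^*$, has sheets $c\lambda_i$.

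\begin{lemma}\label{primitive}
The form $\lambda$ has continuous primitives locally on $Y_a$. It therefore has a period homomorphism $Z_a:\rH_1(Y_a,\ZZ)\to\CC$.
\end{lemma}

\begin{proof}
On a projective resolution $\tilde Y\to Y_a$ the form $\lambda$ is closed, and its local primitives are locally constant on the fibers. So near the fiber over a point $y$ there is a primitive $f$ that vanishes on this fiber. The difference of the two pullbacks of $f$ to $\tilde Y\times_{Y_a}\tilde Y$ has zero differential on each irreducible component. Hence it vanishes near the fiber over $y$, and $f$ descends.
\end{proof}

All norms on a vector space $V$ over a valued field $K$ are assumed to have an orthogonal basis. Any two such norms have a common orthogonal basis, and they induce such norms on subspaces, quotients and tensor constructions \cite[\S1]{BE}. We give the set of norms the distance $\sup|\log(\|\cdot\|/\|\cdot\|')|$. For a subspace $V'$, we write $\det V'$ for a generator of its top exterior power. A decomposition $V=V'\oplus V''$ is orthogonal if and only if $\|\det V'\wedge\det V''\|=\|\det V'\|\,\|\det V''\|$.

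\begin{definition}
A pluriharmonic norm on $V$ over an open set $U\subset X$, with spectral datum $a$, is a continuous family of norms $\|\cdot\|_x$, $x\in U$, with the following property. Locally outside a closed set of Hausdorff codimension at least two, there is a basis $e_1,\dots,e_n$ which is orthogonal at every point and satisfies
\[
d\log\|e_i\|=\re\lambda_i .
\]
Such a basis is called adapted. A normed local system is a $K$-local system on $X$ with a family of norms that is locally of this form.
\end{definition}

We use the same words for spaces of smaller dimension carrying only some of the sheets. The analytic input of this paper is the following theorem. Existence, regularity and pluriharmonicity come from \cite[\S\S2, 6, 7]{GS}; see \cite{Eyssidieux} for the spectral datum and \cite[\S2]{Bakker} for the language of norms.

\begin{theorem}\label{GS}
Over a non-archimedean local field, every direct sum of absolutely irreducible local systems on $X$ carries a pluriharmonic norm, for some $a\in\cA_X$.
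\end{theorem}

Let $0\neq w\in\wedge^lV$. In an adapted basis, $\log\|w\|$ is a maximum of pluriharmonic functions. Being continuous, it is plurisubharmonic on all of $U$. Along a segment $x(t)$ in a chart, it is Lipschitz and
\begin{equation}\label{lipschitz}
\min_{|I|=l}\sum_{i\in I}\re\lambda_i(\dot x)\ \leq\ \frac{d}{dt}\log\|w\|\ \leq\ \max_{|I|=l}\sum_{i\in I}\re\lambda_i(\dot x).
\end{equation}
Indeed, this is clear for segments that miss the exceptional set, and these are dense.

A \emph{splitting} at $x$ is a decomposition $V=\bigoplus_{y\in\pi^{-1}(x)}V_y$, orthogonal near $x$, in which $V_y$ is pluriharmonic and carries the sheets through $y$. Suppose we have two splittings and $y\neq y'$. By \eqref{lipschitz}, the norm of a nonzero linear map $V_y\to V'_{y'}$ is strictly monotone in some direction. If it is at most $1$ near $x$, it is therefore less than $1$. It follows that two splittings differ by an automorphism $g$ with $\|g-1\|<1$. Conversely, such a $g$ is an isometry and carries splittings to splittings. For the same reason, an adapted basis at a point near $x$ remains adapted when each of its vectors is projected to the summand that carries its sheet.

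The next lemma is a variant of the fact that non-critical paths map into an apartment \cite{KNPS}.

\begin{lemma}\label{splitting}
A pluriharmonic norm over $U$ has a splitting at every $x\in U$. The neighborhood of $x$ on which it is valid can be chosen uniformly for all norms over $U$ with spectral datum close to $a$, the summand $V_y$ then carrying the sheets close to $y$.
\end{lemma}

\begin{proof}
Work in a chart and choose a vector $\xi$ such that the numbers $\re y(\xi)$, $y\in\pi^{-1}(x)$, are distinct. Consider the sheets close to the $j$ points with the largest values. Let $l$ be their number and let $F$ be the real part of a primitive of their sum.

Take a segment $[x',x'']$ near $x$, with direction close to $\xi$, that misses the exceptional set. For $w\in\wedge^lV$, the function $\log\|w\|-F$ is locally a maximum of finitely many functions. At most one of them is constant and the others are strictly decreasing. So it is nonincreasing, and if it is constant on an initial interval then it stays constant. An adapted basis at $x'$ provides a $w$ for which this happens. Hence
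\begin{equation}\label{growth}
\max_{0\ne w\in\wedge^lV}\log\frac{\|w\|_{x''}}{\|w\|_{x'}}=F(x'')-F(x').
\end{equation}
By continuity, this holds also for segments that meet the exceptional set. The smallest growth in $\wedge^{n-l}V$ is the growth of $\det V$ minus \eqref{growth}.

Choose a basis orthogonal at both $x_\pm=x\pm\epsilon\xi$, ordered by decreasing growth from $x_-$ to $x_+$. Let $V'$ be spanned by its first $l$ vectors and $V''$ by the others. For $x'$ near $x$, apply \eqref{growth} to $[x_-,x']$ and $[x',x_+]$. Since $\det V'$ has maximal growth from $x_-$ to $x_+$, it has maximal growth on each of the two segments. Likewise $\det V''$ has minimal growth on each. Therefore $V'\oplus V''$ is orthogonal at $x'$, and $\log\|\det V'\|-F$ is constant near $x$.

Expand $\det V'$ in an adapted basis. Consider a term other than the one indexed by our $l$ sheets. The logarithm of its norm is at most $\log\|\det V'\|$, and the difference has no critical point, so the inequality is strict. The same applies to $V''$. Thus the projection onto $V'$ along $V''$ differs from the coordinate projection by an operator of norm less than $1$. The differences of these projections for successive $j$ define the splitting. All choices are uniform for data close to $a$.
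\end{proof}

In particular, adapted bases exist near every point of $X_a^\circ$. Let $V$ be a normed local system and let $\gamma$ be a loop in $Y_a^\circ$, lying on a component of multiplicity $m$. Cover $\pi\circ\gamma$ by open sets with splittings, and compose the diagonal blocks of the successive transition maps that correspond to $\gamma$. The determinant of the composite is well defined up to $\equiv$. We call it the \emph{holonomy} $\chi_V(\gamma)$. We have
\begin{equation}\label{holonomy}
\log|\chi_V(\gamma)|=m\re Z_a(\gamma).
\end{equation}
Uniqueness of the spectral datum over local fields is proved in \cite{DM}. We need it for all valued fields, and for the holonomy as well.

\begin{lemma}\label{unique}
The spectral datum and the holonomy of a normed local system depend only on the semisimplification of the underlying local system.
\end{lemma}

\begin{proof}
Let $V'\subset V$ be a local subsystem. The current $dd^c\log\|\det V'\|$ is positive and exact on $X$, hence zero. Near a point of $X_a^\circ$, expand $\det V'$ in an adapted basis, and let $I$ index a term of largest norm at that point. By the maximum principle this term is largest on a neighborhood. Hence $V'$ has a basis $e_i+\sum_{j\notin I}s_{ij}e_j$, $i\in I$, with $\|s_{ij}e_j\|\leq\|e_i\|$. Together with the $e_j$, $j\notin I$, it forms an adapted basis. So $V'\oplus V/V'$ is a normed local system with the same datum and holonomy as $V$.

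It remains to compare two pluriharmonic norms on one local system. Let $g$ be the identity map, measured from the first norm to the second. The functions $\log\|\wedge^lg\|$ are plurisubharmonic on $X$, hence constant. Write $g$ in adapted bases $(e_j)$ and $(e'_i)$ near a point. An entry of largest norm at that point, say $g_{11}$, has constant norm $\|g\|$ by the maximum principle. So $e_1$ and $e_1'$ belong to the same sheet. Replace $e'_1$ by $g(e_1)$, and $e_j$ by $e_j-(g_{1j}/g_{11})e_1$ for $j>1$. Both bases remain adapted, and $g$ becomes block diagonal. The exterior powers of the second block again have constant norm. By induction there is a basis adapted to both norms, with the same sheets. Such bases compute both invariants.
\end{proof}

\section{The Hitchin map}

Our local systems will be constructed by successive approximation, so we allow an error in the cocycle condition. A \emph{normed local system of precision $R>0$} consists of a finite open cover $(U_i)$ of $X$, pluriharmonic norms on spaces $V_i$ over $U_i$ with a common spectral datum, and locally constant isometries $g_{ij}:V_j\to V_i$ on the overlaps, such that
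\[
\|g_{ij}g_{jl}-g_{il}\|<e^{-R}.
\]
The holonomy is defined as before. Composing transition maps gives a parallel transport along any piecewise smooth path. By \eqref{lipschitz} its norm is at most $e^C$, where $C$ depends only on bounds for the length and the spectral datum. By the ultrametric inequality, a change of subdivision or a homotopy alters the transport by at most $e^{C-R}$. Here $C$ depends on bounds for the datum and for the lengths of the paths in the homotopy, but not on the cover.

We will take ultralimits, as in \cite{Parreau}. Fix a nonprincipal ultrafilter on the integers. The ultraproduct of valued fields $K_\nu$ is the valued field of bounded sequences modulo those whose absolute values tend to zero along the ultrafilter.

\begin{lemma}\label{limit}
Let $V_\nu$ be normed local systems of precision $R_\nu\to\infty$ over fields $K_\nu$ with $|K_\nu^*|=\RR_{>0}$, whose data $a_\nu$ tend to $a$. Then there is a normed local system $V$ over the ultraproduct, with datum $a$, whose characteristic polynomials along loops are the limits of those of $V_\nu$. If $a_\nu$ and $a$ have the same number of distinct sheets, then $\chi_V(\gamma)$ is the limit of representatives of the holonomies of $V_\nu$ along the nearby loops.
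\end{lemma}

\begin{proof}
Fix a finite cover by small convex balls for a Riemannian metric. On each ball, trivialize $V_\nu$ by transport from the center. For $\nu$ large, this trivialization is locally constant up to an error $e^{C-R_\nu}<1$. Automorphisms this close to the identity are isometries, so we get a pluriharmonic norm on a single vector space over the whole ball. Losing a constant in the precision, we may thus assume that the cover does not depend on $\nu$.

Now take ultraproducts of the spaces, norms and transition maps. This is possible by \eqref{lipschitz}, and the cocycle condition becomes exact. Near a point of $X_a^\circ$, the uniform splittings of lemma \ref{splitting} pass to the limit. By \eqref{lipschitz}, the limit norm on each summand is a fixed norm times $\exp\re\int\lambda_i$. So $V$ is pluriharmonic with datum $a$. Finitely many of these splittings compute the holonomy along $\gamma$.
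\end{proof}

The field $k$ has the trivial absolute value. Since it is countable, the locally compact space $\cM^\an$ is metrizable. A point $v$ has a completed residue field $\cH(v)$, see \cite{Berkovich}. We say that a normed local system over an extension of $\cH(v)$ \emph{represents} $v$ if its character is given by $k[\cM]\to\cH(v)$.

Call $v$ a \emph{local point} if it comes from a point of $\cM$ over $\overline{\FF_p(t)}$, with an extension of the $t$-adic absolute value. Local points are dense, by the fundamental theorem of tropical geometry \cite[Theorem 3.2.3]{MS} applied to open subsets of $\cM$ embedded in tori. Theorem \ref{GS} represents them by normed local systems defined over local fields.

\begin{proposition}\label{hitchin-map}
Every $v\in\cM^\an$ is represented by a normed local system. Its spectral datum $h(v)$ depends only on $v$. The map $h:\cM^\an\to\cA_X$ is continuous and proper.
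\end{proposition}

\begin{proof}
Independence of the representative is lemma \ref{unique}. We claim that $h(v_\nu)$ is bounded if the $v_\nu$ are represented and stay in a compact set. If not, pass to a subsequence and raise the absolute values and norms to powers $\epsilon_\nu\to0$, so that $\epsilon_\nu h(v_\nu)\to a\neq0$. The limit in lemma \ref{limit} has datum $a$, and all its characteristic polynomials are integral. By Burnside's theorem and the trace pairing, its semisimplification is bounded. Over a spherically complete extension, where every norm has an orthogonal basis, the semisimplification therefore has a constant pluriharmonic norm. This has datum $0$, contradicting lemma \ref{unique}.

Existence and continuity now follow from lemma \ref{limit} and the density of local points. By \eqref{lipschitz}, a bound on $h(v)$ gives a bound at $v$ on the generators of $k[\cM]$. So $h$ is proper.
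\end{proof}

Raising a seminorm to the power $c>0$ multiplies its datum by $c$. We next show that the holonomy $\chi_v$ of a representative of $v$ is, up to a power, locally a function on $\cM$.

\begin{proposition}\label{units}
Let $U\subset\cA_X$ be a subset on which the number of distinct sheets is constant, and let $\gamma$ be a loop in $Y_a^\circ$ depending continuously on $a\in U$. For every $v\in h^{-1}(U)$ there are an integer $e\geq1$ and an invertible function $u$ on a Zariski neighborhood of $v$ such that
\[
\chi_{v'}(\gamma)^e\equiv u(v')
\]
for all $v'\in h^{-1}(U)$ close to $v$.
\end{proposition}

\begin{proof}
Put $F=\cH(v)$. Represent $v$ over an algebraically closed field $K$, and let $s\in K^*$ represent $\chi_v(\gamma)$. By lemma \ref{unique}, any two isometric $F$-embeddings $\iota,\iota'$ of $K$ in a valued field satisfy $\iota(s)\equiv\iota'(s)$.

Suppose that $|\sum b_is^i|=\max|b_is^i|$ for all polynomials over $F$. For $\zeta\in k^*$ different from $1$, the map $s\mapsto\zeta s$ is then an isometry of $F(s)$. Amalgamating two copies of $K$ along it gives a contradiction. So the equality fails for some polynomial, and one of its roots $s'$ satisfies $s'\equiv s$. The same amalgamation argument shows that all conjugates of $s'$ over $F$ are $\equiv s$. Taking their product, we get $s^e\equiv u(v)$ for some $e$ and some quotient $u$ of regular functions that do not vanish at $v$.

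Let $v_\nu\to v$ in $h^{-1}(U)$. The limit of representatives of the $v_\nu$ represents $v$. By lemmas \ref{limit} and \ref{unique}, the congruence holds at $v_\nu$ for a set of indices belonging to the ultrafilter. As the sequence is arbitrary, it holds near $v$.
\end{proof}

\section{Rescaling the sheets}

In this section we deform a germ of pluriharmonic norm with datum $a$ to one with datum $ca$. This is trivial over $X_a^\circ$. At a singular point it amounts to the deformation of a Stokes structure, and our argument follows the theory of good Stokes structures, see \cite{Mochizuki}. In this section and the next we assume that $|K^*|=\RR_{>0}$.

Let $\Omega\subset\{\re c>0\}$ be a compact rectangle with sides parallel to the axes, possibly a segment or a point. Let $f$ be a primitive of $\lambda$ on $\pi^{-1}(U)$, with values $f_1,\dots,f_n$ on the sheets.

\begin{definition}
A finite family over $U\times\Omega$ is a continuous family of norms $\|\cdot\|_{x,c}$ on $V$ with the following property. For $x$ outside a nowhere dense analytic subset of $U$, and all $c$, there is a basis which is orthogonal near $(x,c)$ and satisfies
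\[
\log\|e_i\|=\re(cf_i)+b_i .
\]
Locally on $U$, the bases and the constants $b_i$ can be taken from a finite set. A pluriharmonic norm is finite if it is locally a finite family for $\Omega=\{1\}$.
\end{definition}

Lemma \ref{splitting} and the remarks before it apply to these families near any point $(x,c)$. The proofs are the same, with segments taken in $U\times\Omega$. Projecting the bases shows that the summands of a splitting are again finite.

\begin{lemma}\label{finite}
A pluriharmonic norm that comes from a local field $K_0$ is finite.
\end{lemma}

\begin{proof}
Apartments are subcomplexes of the building, which is locally finite. So for $x'$ near $x$, a basis orthogonal at $x'$ is orthogonal at $x$. After rescaling their vectors, such bases lie in a compact set. A sufficiently small change of a basis keeps it adapted, so finitely many bases suffice and the $b_i$ are bounded.

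The classes of the $\log\|e_i\|_{x'}$ modulo the discrete group $\log|K_0^*|$ are, up to order, invariants of the norm at $x'$. Two adapted bases on an open set therefore have the same classes of constants $b_i$. These classes are thus constant on $U\cap X_a^\circ$, which is connected when $U$ is a ball. Hence only finitely many $b_i$ occur.
\end{proof}

\begin{proposition}\label{rescale}
Consider a germ at $x$ of a finite pluriharmonic norm, all of whose sheets pass through one point $y$. Take $f(y)=0$ and assume that $1\in\Omega$. Then the norm extends to a unique germ of finite family along $\{x\}\times\Omega$. The norm $\|\cdot\|_{x,c}$ does not depend on $c$.
\end{proposition}

\begin{proof}
We first pass to the residue field. In a finite family, continuity shows that $\|\cdot\|_{x,c}$ takes finitely many values, so it is independent of $c$. After shrinking $U$, all the bases in use are orthogonal for it. We rescale them to be orthonormal, so that $b_i=0$. Two such bases define the same norm at $(x',c)$ if and only if the transition matrix and its inverse satisfy
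\[
\log|g_{ij}|+\re c(f_i-f_j)\leq0 .
\]
For $x'$ near $x$ this is automatic when $|g_{ij}|<1$. So the condition depends only on the reductions of the bases. We may therefore replace $K$ by its residue field, with the trivial absolute value.

Choose a nowhere dense analytic subset of $U$ that contains $x$, the complement of $X_a^\circ$, the exceptional sets in question, and the points where $f$ takes equal values on distinct sheets. Outside it, take a Galois cover on which the sheets are single valued. Extend the cover to a proper map $U'\to U$ from a manifold, such that the preimages of the subset and of $x$ are normal crossing divisors. Now let $f_1,\dots,f_m$ denote the distinct branches of $f$. Each $f_i-f_j$ is locally a monomial times a unit.

Let $S$ be the compact fiber over $x$ in the real oriented blow-up of $U'$ along the divisor. The functions $\arg(f_i-f_j)$ extend to $S$. If $z_1=0$ is a local component of the preimage of $x$, then $z_1$ divides every $f_i-f_j$. So all these arguments have positive derivative in $\theta=\arg z_1$. Each point of $S\times\Omega$ therefore has a neighborhood $J\times Q$, with $J$ a closed interval in $\theta$, on which each $\re c(f_i-f_j)$ behaves in one of two ways off the boundary of the blow-up. Either it has constant sign, or it changes sign exactly once on each line $J\times\{q\}$, away from the ends. We call such a neighborhood a box. We use only the part of $Q$ that is off the boundary and as close to $S$ as needed, and we take this part connected.

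A family is locally given by a grading $V=\bigoplus V_i$. A nonzero block $V_j\to V_i$ is allowed in a change of grading where $\re c(f_i-f_j)\leq0$. We claim that one grading serves on a whole line $J=[\theta_0,\theta_1]$. Suppose that one serves on $[\theta_0,\theta]$ and another on $[\theta,\theta']$, where the $\re cf_i$ are distinct at $\theta$. The transition matrix is block triangular for their order at $\theta$. It factors as $g_1g_2$, where the blocks of $g_1$ are allowed at both $\theta_0$ and $\theta$, and the off-diagonal blocks of $g_2$ are allowed at $\theta$ but not at $\theta_0$. Then $g_1$ is allowed on $[\theta_0,\theta]$ and $g_2$ on $[\theta,\theta']$. Changing the two gradings by these factors makes them equal. This proves the claim.

At each end of the box the $\re cf_i$ are distinct, so the norm defines a flag in $V$ that is constant along $Q$. Two gradings compatible with both end flags differ by blocks allowed at both ends, hence allowed everywhere. Thus one grading serves on the whole box, and the family there is determined by the two flags. These flags do not depend on $c$. Uniqueness follows, since $S$ is compact and $\Omega$ is compact and connected.

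For existence, suppose that the norm has been constructed for one value $c$. Cover $S$ by finitely many boxes, and use the grading on each box to define a norm for another value $c'$. Shrink the boxes so that they still cover $S$ and are relatively compact in the original ones. The maps $\arg(f_i-f_j)$ are open on $S$. So a block allowed on an overlap of the original boxes has $\arg c(f_i-f_j)$ at distance more than some $\eta>0$ from $\pm\pi/2$ on the smaller overlap, near $S$. Here $\eta$ depends only on the boxes. The new norms therefore glue whenever $|\arg(c'/c)|\leq\eta$. By compactness, finitely many systems of boxes suffice for all arguments occurring in $\Omega$. So finitely many steps, which agree by uniqueness, give the family on all of $\Omega$.

By uniqueness again, the family is Galois invariant and descends to the complement of an analytic subset of $U$. It is uniformly Lipschitz there and uses finitely many bases, so it extends to $U$.
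\end{proof}

By uniqueness, an isometry of germs is an isometry for all $c$. To compare the extensions at different points we need one more lemma.

\begin{lemma}\label{simultaneous}
Consider a finite family over $U\times\Omega$, and let $x\in U$. There is a decomposition $V=\bigoplus_{y\in\pi^{-1}(x)}V_y$ that is a splitting at $(x,c)$ for all $c\in\Omega$.
\end{lemma}

\begin{proof}
Splittings exist locally in $c$. By the first step of the previous proof, the norm $\|\cdot\|_{x,c}$ on a summand $V_y$ is a fixed norm times $\exp\re(cf(y))$.

Suppose that two splittings serve on adjacent vertical segments $C_-$ and $C_+$. They differ by an automorphism $g$ with $\|g-1\|<1$ on $\{x\}\times(C_-\cap C_+)$. Order the points $y$ by $\im f(y)$. Off-diagonal blocks on one side of the diagonal do not increase in norm as $c$ moves into $C_-$, and those on the other side do not increase as $c$ moves into $C_+$. Gaussian elimination gives $g=g_-g_+$, with $g_\pm$ block triangular of the corresponding type and $\|g_\pm-1\|<1$. Change the first splitting by $g_-$ and the second by $gg_+^{-1}g^{-1}$. They remain splittings on $C_-$ and $C_+$ respectively, and they become equal.

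So each full vertical segment of $\Omega$ has a splitting, which then serves on a thin vertical strip. Repeat the argument for adjacent strips, ordering the points by $\re f(y)$.
\end{proof}

\section{Twisting by characters of the spectral cover}

Let $V$ be a finite normed local system of precision $R$, with datum $a$ and transition maps $\bar g_{ij}$. Write $Y=Y_a$ and $Z=Z_a$. We will twist $V$ by the universal character of a free quotient $H$ of $\rH_1(Y,\ZZ)$, in each of two situations:
\begin{enumerate}
\item[(I)] $H=\rH_1(Y,\ZZ)/\ker(\im Z)$ and $\Omega=1+i[-T,T]$.
\item[(II)] No value of $Z$ is a nonzero real number, $H=\rH_1(Y,\ZZ)/\text{torsion}$ and $\Omega=[1,T]+i[-T,T]$.
\end{enumerate}
The large number $T$ will depend on $R$. Let $\hat Y\to Y$ be the principal $H$-cover. In both situations, $\re((c-1)\lambda)$ has a primitive $\phi_c$ on $\hat Y$, affine in $c\in\Omega$, with $\phi_1=0$.

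Since $\pi$ is finite, the sheaf $\pi^{-1}C^\infty_X$ on $Y$ has partitions of unity. So every homomorphism $H\to\RR$ is realized by a function $\alpha$ on $\hat Y$ with $\alpha(\gamma\hat y)=\alpha(\hat y)+\alpha(\gamma)$, which near each $\hat y$ is the pullback of a smooth germ $\alpha_{\hat y}$ on $X$. Choose $\alpha$ linearly in the homomorphism. For $y,y'$ in one fiber of $\pi$, the covector $d\alpha_y-d\alpha_{y'}$ vanishes when $(y,y')$ is near the diagonal. We can therefore choose a norm on $\Hom(H,\RR)$ such that, for a fixed hermitian metric on $X$,
\begin{equation}\label{alpha}
|d\alpha_y-d\alpha_{y'}|\leq\tfrac12\|\alpha\|\,|y-y'| .
\end{equation}

A \emph{weight} is a pair $w=(c,\alpha)$ with $c\in\Omega$ and $\|\alpha\|\leq\re c$. Put
\[
w(\gamma)=\re((c-1)Z(\gamma))+\alpha(\gamma),\qquad \gamma\in H.
\]
It defines a Gauss norm on the group algebra $K[H]$, with $|z^\gamma|_w=e^{w(\gamma)}$. We choose $T$ so large that
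\begin{equation}\label{no-discs}
\max_w w(\gamma)\geq R+1\qquad\text{for all }\gamma\in H\setminus\{0\}.
\end{equation}
This is possible. The weights $(1,\alpha)$ take care of all but finitely many $\gamma$. For each of the others, use $(1\pm iT,0)$ if $\im Z(\gamma)\neq0$. If $\im Z(\gamma)=0$, we are in situation (II) and $Z(\gamma)=0$, and we use $(T,\alpha)$.

We now define local models for the twist. Choose a splitting of $V$ at $x$, and extend its summands by proposition \ref{rescale}. Consider the free $K[H]$-module
\[
\bV_x=\bigoplus_{\hat y\mapsto x}V_y ,
\]
where $y$ is the image of $\hat y$ in $Y$. For a weight $w$ and a point $x'$ near $x$, make this sum orthogonal and give the summand indexed by $\hat y$ the norm
\begin{equation}\label{model}
\exp\bigl(\phi_c(\hat y)+\alpha_{\hat y}(x')\bigr)\,\|\cdot\|_{x',c}.
\end{equation}
Setting all $z^\gamma$ equal to $1$ recovers $V$ near $x$; we call this specialization. For a $K[H]$-linear map between models, let $\ord_w$ be minus the logarithm of its norm. Write $\ord$ for $\ord_{(1,0)}$, and also for minus the logarithm of the norm on $\End V$. A map is a \emph{contraction} on an open set if $\ord_w\geq0$ there for all weights.

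For $x'$ near $x$, there is a germ at $x'$ of an isomorphism
\begin{equation}\label{compare}
\bV_x\simeq\bV_{x'}
\end{equation}
which is an isometry for all weights and specializes to the identity up to positive order. Indeed, split each $V_y$ at $x'$ by lemma \ref{simultaneous}. By uniqueness in proposition \ref{rescale}, the family on the summand at $y'$ is its own canonical extension multiplied by $\exp\re((c-1)f(y'))$. This factor is $\exp(\phi_c(\hat y')-\phi_c(\hat y))$, as \eqref{model} requires. Finally, any two splittings at $x'$ differ by an isometry that is the identity up to positive order.

At the center $x$, the logarithms of the norms \eqref{model} are affine in $w$. By \eqref{compare}, $\ord_w$ is therefore concave in $w$ at every point.

Choose a lift of each $y$. An endomorphism of $\bV_x$ is then a sum of terms $z^\gamma\psi$ with $\psi\in\Hom(V_{y'},V_y)$, and its order is the minimum of their orders. The next lemma is where the complex structure is used.

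\begin{lemma}\label{blocks}
Let $r>0$. The following holds on a neighborhood of $x$ in a chart.
\begin{enumerate}
\item If $y\neq y'$, there is an open cone of directions along which all the functions $\ord_w(z^\gamma\psi)$ increase, at a rate bounded below by a positive constant.
\item If $y=y'$ and $\gamma\neq0$, every contraction $z^\gamma\psi$ has order greater than $R$.
\item If $y=y'$, every $\psi$ of order greater than $r$ is a contraction.
\end{enumerate}
\end{lemma}

\begin{proof}
The covector $y-y'$ is complex linear. So there is a unit vector $\xi$ on which it takes the real value $-|y-y'|$. By \eqref{lipschitz} and \eqref{alpha}, the derivative of $\ord_w(z^\gamma\psi)$ along $\xi$ is at least $\frac12|y-y'|\re c$, up to an error that tends to zero at $x$ uniformly in $w$, $\gamma$ and $\psi$. The same estimate holds for nearby directions. This proves the first assertion.

If $y=y'$, then $\ord_w(z^\gamma\psi)=\ord(\psi)-w(\gamma)$ at $x$. Near $x$ this holds up to a uniformly small error, by \eqref{lipschitz}. This gives the third assertion, and the second follows from \eqref{no-discs}.
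\end{proof}

In particular, a germ of contraction of $\bV_x$ has positive order if its specialization has positive order. So \eqref{compare} is unique up to positive order.

\begin{theorem}\label{twist}
After refining the cover and conjugating the $\bar g_{ij}$ by isometries, there are models $\bV_i$ over $U_i$ and locally constant contractions $g_{ij}:\bV_j\to\bV_i$, with $g_{ii}=1$, such that
\begin{equation}\label{lift}
\ord(g_{ij}g_{jl}-g_{il})>R,\qquad \ord(g_{ij}|_{z=1}-\bar g_{ij})>R .
\end{equation}
Up to positive order, the $g_{ij}$ are given by the maps \eqref{compare}.
\end{theorem}

\begin{proof}
The maps \eqref{compare} are unique up to positive order. On a fine enough cover they therefore give isometries $g_{ij}$ that satisfy \eqref{lift} with $0$ in place of $R$. After shrinking the open sets, they satisfy it with some $r>0$. It suffices to pass from $r$ to $r'=\min(3r/2,R)$.

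On each $U_i$, let $\cR^{>s}$ be the sheaf of contractions of $\bV_i$ of order greater than $s$, and let $\cE^{>s}$ be the sheaf of endomorphisms of $V_i$ of order greater than $s$. For $r/2<s\leq r'$, the two-term complexes given by specialization,
\[
C_s=\bigl[\cR^{>s}/\cR^{>r'}\longrightarrow\cE^{>s}/\cE^{>r'}\bigr],
\]
glue over $X$, because the errors in the transition maps have order greater than $r$. The two errors in \eqref{lift} form a \v{C}ech hypercocycle of degree two for $C_r$. If it is a coboundary on a refinement, we correct the $g_{ij}$ by sections of $1+\cR^{>r}$ and conjugate the $\bar g_{ij}$ by sections of $1+\cE^{>r}$. As $2r\geq r'$, this gives \eqref{lift} with $r'$. So it is enough to prove that
\begin{equation}\label{acyclic}
R\Gamma(X,C_r)=0 .
\end{equation}

Let $s$ vary. The $C_s$ are the restrictions of a complex $C=[\cF\to\cG]$ on $X\times(r/2,\infty)$, where the stalks of $\cF$ and $\cG$ at $(x,s)$ are the images of $\cR_x^{>s}$ and $\cE_x^{>s}$ modulo order greater than $r'$. It is zero for $s\geq r'$. We claim that its microsupport contains no nonzero multiple of $ds$.

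Near $(x,s)$ we compute with the model $\bV_x$. There $C$ is a direct sum indexed by the pairs $(y,y')$. The summands with $y=y'$ are acyclic, by the last two parts of lemma \ref{blocks}. Suppose that $y\neq y'$. By the first part, the summands of $\cF$ and $\cG$ are each a quotient of two subsheaves of a constant sheaf, whose stalks increase along all directions in an open convex cone around some $(\xi,0)$. Such a subsheaf is locally pulled back from the topology defined by a smaller cone. So every covector in its microsupport has constant sign on that cone \cite[Proposition 5.2.3]{KS}. Since $ds$ takes both signs there, the claim follows.

As $X$ is compact, the direct image of $C$ on $(r/2,\infty)$ has microsupport in the zero section, and its cohomology sheaves are locally constant \cite[Propositions 5.4.4 and 5.4.5]{KS}. They vanish for $s>r'$. Proper base change at $s=r$ gives \eqref{acyclic}.
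\end{proof}

Suppose that $c$ and $2c-1$ lie in $\Omega$. Let $K_c$ be the completed fraction field of $K[H]$ for the weight $(c,0)$. By concavity, a contraction of order greater than $R$ has $\ord_{(c,0)}>R/2$. So the theorem yields a finite normed local system $V_c$ over $K_c$, of precision $R/2$ and with datum $ca$.

Over $X_a^\circ$, the transition maps respect the summands indexed by $\hat Y$ up to positive order, and act on them as the transition maps of $V$ do. For a loop $\gamma$ in $Y_a^\circ$ of multiplicity $m$, we therefore have
\begin{equation}\label{twisted-holonomy}
\chi_{V_c}(\gamma)\equiv z^{m\gamma}\chi_V(\gamma).
\end{equation}

Call nonzero elements $s_1,\dots,s_l$ of a valued field over $k$ \emph{independent} if the absolute value of every polynomial in them over $k$ is the largest absolute value of its terms. This says that they are algebraically independent in the graded residue field. It is unaffected by $\equiv$ and by taking positive powers.

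\begin{proposition}\label{independent}
Let $v$ be a local point that lies on a component $M$ of $\cM$ and on no other, and let $a=h(v)$. For all $c\in1+i\RR$ outside a countable set, there is a point $v'\in M^\an$ with $h(v')=ca$ and the following property. If loops $\gamma_1,\dots,\gamma_l$ in $Y_{ca}^\circ$ are linearly independent in $\rH_1(Y_{ca},\QQ)$, then the $\chi_{v'}(\gamma_j)$ are independent.
\end{proposition}

\begin{proof}
Exclude those $c$ for which some period of $ca$ is a nonzero real number. By theorem \ref{GS} and lemma \ref{finite}, $v$ is represented by a finite normed local system $V$. Regard it as having precision $4R$. Situation (I) gives $V'=V_c$, of precision $2R$ and datum $ca$. Situation (II) applies to $V'$ and gives $V''=(V')_1$, of precision $R$ and datum $ca$. Let $R\to\infty$ and apply lemma \ref{limit} to $V''$. The limit represents a point $v'\in\cM^\an$ with $h(v')=ca$. By \eqref{twisted-holonomy}, the holonomies of $V''$ along the $\gamma_j$ are independent. This passes to the limit.

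It remains to show that $v'$ lies on $M$. Choose $\Delta\in k[\cM]$ that vanishes on the other components and not at $v$. Express it as a polynomial in the coefficients of the characteristic polynomials along finitely many loops. Evaluate this expression on the transports defined by the $g_{ij}$ of the first twist. We get $\Delta_R\in K[H]$, whose specialization tends to $\Delta(v)$ as $R\to\infty$. So $|\Delta_R|_{(1,0)}\geq|\Delta(v)|$ for large $R$. By \eqref{lipschitz}, $|\Delta_R|_{(\bar c,0)}$ is bounded above independently of $R$. Gauss norms are logarithmically convex, so
\[
|\Delta_R|_{(c,0)}\geq|\Delta_R|_{(1,0)}^2\big/|\Delta_R|_{(\bar c,0)} .
\]
Thus $|\Delta(V')|$ is bounded away from zero. For the second twist we use only the weight $(1,0)$, and specialization shows that $|\Delta(V'')|\geq|\Delta(V')|$ for large $R$. Hence $\Delta(v')\neq0$.
\end{proof}

\section{The image of a component}

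Fix a component $M$ of $\cM$ and restrict $h$ to $M^\an$. Let $A$ be an irreducible component of the Zariski closure of $h(M^\an)$. The closure is stable under $\RR_{>0}$, hence under $\CC^*$, and so is $A$.

Choose a smooth dense Zariski open subset $A^\circ\subset A$ that misses the other components. We shrink it so that the number of distinct sheets is constant and the pairs $(Y_a,Y_a^\circ)$ form a topologically locally trivial family \cite{Verdier}. We also require that a resolution of the total space be smooth over $A^\circ$, with fibers $\tilde Y_a$ that resolve the $Y_a$.

The map $\rH_1(Y_a^\circ)\to\rH_1(\tilde Y_a)$ is surjective, and the image of $\rH^1(Y_a,\QQ)$ in $\rH^1(\tilde Y_a,\QQ)$ is $\mathrm{Gr}^W_1\rH^1(Y_a,\QQ)$. So the image of $\rH_1(Y_a^\circ,\QQ)$ in $\rH_1(Y_a,\QQ)$ has dimension
\[
2g=\dim\mathrm{Gr}^W_1\rH^1(Y_a,\QQ).
\]
Over a small connected open set $U\subset A^\circ$, choose loops $\gamma_1,\dots,\gamma_{2g}$ in $Y_a^\circ$ that form a basis of this image, with multiplicities $m_j$. Put
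\[
P:U\to\RR^{2g},\qquad P(a)=\bigl(m_j\re Z_a(\gamma_j)\bigr)_j .
\]

\begin{lemma}\label{immersion}
The map $P$ is an immersion. In particular $\dim A\leq g$.
\end{lemma}

\begin{proof}
On the resolved total space, the holomorphic two-form $d\lambda$ vanishes along the fibers. Its contraction with any lift of a tangent vector $\dot a$ therefore gives a well defined holomorphic one-form $\dot\lambda$ on $\tilde Y_a$. On $Y_a^\circ$ this form is the derivative of the sheets, so its periods are the derivatives of the periods of $\lambda$. Suppose that $dP(\dot a)=0$. By lemma \ref{primitive} and local triviality, all periods of $\re\dot\lambda$ vanish. As $\tilde Y_a$ is compact, $\dot\lambda=0$, and so $\dot a=0$.
\end{proof}

We recall two facts on Berkovich spaces. The points of $(\Gm^l)^\an$ at which the coordinates are independent form a closed subset, the skeleton, which $\log|\cdot|$ identifies with $\RR^l$. Let $u$ be a morphism from a Zariski open subset of $M$ to $\Gm^l$, and suppose that $u(v)$ lies in the skeleton. Then $v$ lies over the generic point of $\Gm^l$, so $u$ is flat at $v$ and $l\leq\dim M$. First, $u$ is open near $v$ \cite[\S9.2]{Ducros}. Second, the fiber through $v$ has pure dimension $\dim M-l$. So every neighborhood of $v$ in this fiber contains an Abhyankar point, whose graded residue field has transcendence degree $\dim M$ over $k$ \cite[\S1.4]{Ducros}.

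\subsubsection*{Proof of theorem \ref{main}}

The first assertion is proposition \ref{hitchin-map}. The image of $h$ meets $A^\circ$. Let $U$ be a neighborhood of any point of the intersection, so small that $P$ is injective. Let $S\subset h^{-1}(U)$ be the set of points at which $\chi(\gamma_1),\dots,\chi(\gamma_{2g})$ are independent.

The open set $h^{-1}(U)$ contains a local point that lies on no other component. Proposition \ref{independent}, with $c$ close to $1$, shows that $S$ is not empty.

By proposition \ref{units} and \eqref{holonomy}, near each point of $h^{-1}(U)$ there are an integer $e$ and a map $u$ to $\Gm^{2g}$ such that
\[
\log|u|=e\,P\circ h,
\]
and such that $S$ is locally the preimage of the skeleton. So $S$ is closed in $h^{-1}(U)$, we have $\dim M\geq2g$, and $P(h(S))$ is open in $\RR^{2g}$. With lemma \ref{immersion}, this gives $\dim A=g$ and shows that $h(S)$ is open in $U$. It is also closed in $U$, because $h$ is proper. Hence $h(S)=U$.

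The image of $h$ is thus open and closed in the connected set $A^\circ$. It contains $A^\circ$, and by properness it contains $A$. Since this applies to every component of the Zariski closure, the image is algebraic.

Suppose finally that $\dim M>2g$, and fix $a\in U$. Near each of its points, $S\cap h^{-1}(a)$ coincides with a fiber of $u$. It therefore contains an Abhyankar point. At that point the elements
\[
\chi(\gamma_1),\ \dots,\ \chi(\gamma_{2g}),\ \varphi
\]
are independent for some $\varphi\in k[M]$. Let $S'$ be the set of all points of $h^{-1}(a)$ where $\varphi\neq0$ and these elements are independent. It is closed in $\{\varphi\neq0\}$, and $h^{-1}(a)$ is compact. So $|\varphi|$ attains a maximum on $S'$, at a point $v$. But $(u,\varphi)$ is open near $v$. We can therefore increase $|\varphi|$ while staying over the skeleton of $\Gm^{2g+1}$ and keeping $|u|$ fixed. As $P$ is injective, the new point lies in $S'$. This contradiction shows that $\dim M=2g$, and proves \eqref{main-formula}. \qed

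\medskip

Corollary \ref{even} follows, since the components and their dimensions do not change under an extension of $k$.

\begin{example}\label{example}
Let $n\geq3$ and $\Gamma=\SL_n(\FF_p[t_1,\dots,t_r])$. By a theorem of Suslin \cite{Suslin}, it is generated by the elementary matrices $e_{ij}(s)$. Evaluating the variables gives an $r$-dimensional family of characters. Let $\rho$ be a point of a component that contains this family. The character of the finite subgroup $\SL_n(\FF_p)$ is constant on the component, so we may assume that $\rho$ is the standard representation on this subgroup.

The matrix $\rho(e_{ij}(s))$ commutes with $e_{il}(1)$ for $l\neq i$ and with $e_{lj}(1)$ for $l\neq j$, and its $p$-th power is $1$. It is therefore of the form $e_{ij}(\varphi_{ij}(s))$. The commutator relations show that all the $\varphi_{ij}$ are equal to one ring homomorphism to $k$. So the component has dimension $r$. For odd $r$, corollary \ref{even} shows that $\Gamma$ is not the fundamental group of a smooth complex projective variety.
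\end{example}

\begin{remark}
Theorem \ref{main} attaches to each prime $p$ a complex subvariety $h(\cM^\an)$ of $\cA_X$. We do not determine which subvarieties occur, nor how they compare with the image of the complex Hitchin map.
\end{remark}

\end{document}
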